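\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}\newcommand{\bL}{\mathbb L}\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}\newcommand{\bW}{\mathbb W}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\Nm}{N}
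\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[CM cycles and the Jacquet--Langlands correspondence]{CM cycles on Shimura curves,\\ and the Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a newform $f$ of even weight $k\geq4$, with trivial character and without complex multiplication. Each Shimura curve to which $f$ transfers carries CM cycles defined over $\QQ$. The conjectures of Beilinson and Bloch predict that all of them are proportional, although in general no correspondence is known between the Kuga--Sato varieties on which they live. We prove this prediction for their Abel--Jacobi images, in the complex and all the $\ell$-adic realizations at once. The images span a space of dimension at most one over the Hecke field, and this space does not depend on the quaternion algebra.

As an application, when $f$ has sign $-1$, the central derivatives of its anti-cyclotomic $p$-adic $L$-functions at inert primes $p$ dividing the level exactly once are algebraic multiples of the $p$-adic Abel--Jacobi images of a single classical Heegner cycle.
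\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $k=2m+2\geq4$, with trivial character, Hecke field $L$ and sign $\epsilon(f)$. We assume throughout that $f$ has no complex multiplication. There are several families of algebraic cycles attached to $f$: the Heegner cycles over modular curves, and the CM cycles over the Shimura curves $X_B$, one family for each indefinite quaternion algebra $B$ to which $f$ transfers \cite{Bes}. Different arithmetic questions lead to different families. For instance, Iovita--Spie\ss{} \cite{IS} and Masdeu \cite{Mas} express derivatives of the anti-cyclotomic $p$-adic $L$-function of \cite{BDIS} through cycles over $X_B$, where $B$ must ramify at $p$. It is natural to ask whether all these families define the same object.

For the cycles defined over $\QQ$, the conjectures of Beilinson and Bloch predict that they do. In weight two this is known. The Jacobians are related by Faltings' theorem. If $L'(f,1)=0$ the points are torsion by the Gross--Zagier formula, and if $f$ has analytic rank one they lie in a group of rank one by Kolyvagin's theorem. In higher weight every step of this argument is missing. The Jacquet--Langlands correspondence is not known to be algebraic, the height pairing is not known to be definite, and there is no Mordell--Weil theorem. When an Euler system shows that a Selmer group has rank one, it yields a constant of proportionality which is only $\ell$-adic, may depend on $\ell$, and says nothing about the complex Abel--Jacobi map.

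The results known so far concern one tower of curves at a time, and generalize the theorem of Gross, Kohnen and Zagier \cite{GKZ}. Hopkins \cite{Hop} formulated a conjecture for $X_0(N)$. Xue \cite{Xue}, Zemel \cite{Zem} and Bruinier--Ehlen--Yang \cite{BEY} obtained versions for heights or for quotients of the group of cycles. Recently Du \cite{Du} proved modularity in the Chow group over $X_0(N)$. In another direction, Ichino and Prasanna \cite{IP} realized the Jacquet--Langlands correspondence by a Hodge class. Their theorem excludes the base field $\QQ$, obtains Galois invariance under a conjecture of Kottwitz, and does not consider cycles. This paper compares the cycles on different towers.

Let $M_f$ be the realization of Scholl's motive, twisted to have weight $-1$. It is a Hodge structure of rank two over $L$, with a Galois action on each $M_f\otimes\QQ_\ell$. Let $H_B$ be the analogous cohomology group of $X_B$. By a morphism $H_B\to M_f$ we mean a morphism of Hodge structures which is Galois equivariant for every $\ell$. A CM cycle $z$ over $X_B$ which is defined over $\QQ$, together with a morphism $\lambda$, gives an element
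\[
\lambda_*\AJ(z)\in J(M_f):=(M_f\otimes\RR)/M_f\times\prod_\ell H^1(\QQ,M_f\otimes\QQ_\ell).
\]
Let $\cL_B(f)$ be the $L$-span of these elements, as the level, $z$ and $\lambda$ vary. Write $\cL(f)$ for this space when $B=M_2(\QQ)$. Our main result is the following (see Theorem~\ref{thm:main} for a more precise form).

\begin{thm*}
For every indefinite quaternion algebra $B$ to which $f$ transfers there are nonzero morphisms $H_B\to M_f$, and
\[
\cL_B(f)=\cL(f).
\]
This space has dimension at most one over $L$, and it is zero if $\epsilon(f)=+1$.
\end{thm*}

Thus every rational CM cycle is a multiple of one classical Heegner class $z_f$, with an algebraic constant which is the same in all realizations. In particular, whether the complex or the $\ell$-adic Abel--Jacobi map vanishes on these cycles does not depend on $B$. There is no hypothesis on the level, on the residual representations or on the order of vanishing of $L(f,s)$.

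The proof takes place on a Shimura fourfold $S$ containing a union of components of $X_B\times X$, where $X$ is a modular curve. Both $S$ and the idea of restricting a theta class from it are due to Ichino and Prasanna. The new point is that, for a CM point $P$ of $X_B$, the curve $\{P\}\times X$ also lies on a Picard modular surface $T$ inside $S$. On $T$ the theta class is a sum of products of classes of degree one, by a factorization of the kind used in \cite{BMM}. We compute the restriction to $\{P\}\times X$ in two ways. Through $X_B\times X$ it is the transfer of the CM cycle. Through $T$ it is the restriction to the diagonal of a Hecke correspondence on $X\times X$, which is a Chow--Heegner class in the sense of \cite{DRS}, and hence a sum of classical Heegner cycles.

Section~\ref{sec:real} fixes the language of realizations. Section~\ref{sec:curves} introduces Shimura curves and their CM cycles. Section~\ref{sec:half} treats the modular curve, using forms of half-integral weight. Section~\ref{sec:four} constructs the fourfold and its theta classes. The comparison and its application to $p$-adic $L$-functions are in Section~\ref{sec:comp}, and Section~\ref{sec:concl} describes what remains open.

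\section{Realizations}\label{sec:real}

Fix $\ol\QQ\subset\CC$. In this section $F$ is either $\QQ$ or a quadratic imaginary field.

\subsection{Absolute cohomology}
Let $\cR_F$ be the abelian tensor category of mixed $\QQ$-Hodge structures $H$ endowed, for every $\ell$, with a continuous action of $G_F$ on $H\otimes\QQ_\ell$. An element of $\Hom_{\cR_F}(\QQ,H)\subseteq H$ is called an \emph{invariant class}. Set
\[
J_F(H):=\Ext^1_{\mathrm{MHS}}(\QQ,H)\times\prod_\ell H^1(G_F,H\otimes\QQ_\ell).
\]
We also use objects with coefficients in a number field. Morphisms and $J_F$ commute with extension of coefficients, so we enlarge the coefficient field inside $\ol\QQ$ whenever convenient, and $H_\CC$ denotes the extension along the fixed embedding into $\CC$.

A \emph{coefficient system} $\bW$ on a smooth variety $Y/F$ is a polarized variation of Hodge structure whose $\ell$-adic completions, with their polarization, descend to $Y$. Ours will come from algebraic representations of the group of a Shimura variety. The geometric cohomology $H^i(Y,\bW)$ is an object of $\cR_F$. Write $H^i_{\mathrm{abs}}(Y,\bW)$ for the product of the absolute Hodge cohomology of $Y_\CC$ \cite{SaM} and the continuous $\ell$-adic cohomologies of $Y$ \cite{Jan}. These groups have the usual pull-backs, Gysin maps and cup products. The Leray and Hochschild--Serre spectral sequences give the following functorial statements.
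\begin{enumerate}
\item[(A1)] If $H^0(Y,\bW)=0$, the classes in $H^2_{\mathrm{abs}}(Y,\bW)$ which vanish in geometric cohomology form the group $J_F(H^1(Y,\bW))$.
\item[(A2)] If also $H^1(Y,\bW)=0$, every invariant class $c\in H^2(Y,\bW)$ has a unique lift $\hat c\in H^2_{\mathrm{abs}}(Y,\bW)$.
\end{enumerate}

\subsection{Two lemmas}

\begin{lemma}\label{lem:ss}
Suppose that $Y$ has a projective compactification over $F$ whose boundary has codimension greater than $i$. Then $H^i(Y,\bW)$ is semisimple in $\cR_F$, and so is any tensor product of such objects.
\end{lemma}
\begin{proof}
A general linear section $Y'$ of dimension $i$ misses the boundary, so it is smooth and projective. The pair $(Y,Y')$ is $i$-connected by the Lefschetz theorem for quasi-projective varieties \cite{GM}. Hence $H^i(Y,\bW)$ embeds in $H^i(Y',\bW)$. The latter is a pure Hodge structure, polarized by a form built from the cup product, the hyperplane class and the polarization of $\bW$. This form is Galois equivariant, so the orthogonal complement of a subobject is a complementary subobject. Tensor products inherit such forms.
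\end{proof}

We will use the lemma as follows: an invariant class in the image of a semisimple object is the image of an invariant class.

\begin{lemma}\label{lem:higgs}
Let $F^a$ be the last nonzero step of the Hodge filtration of $\bW$. If the map $\Omega^i\otimes F^a\to\Omega^{i+1}\otimes F^{a-1}/F^a$ induced by the connection is injective, then $F^{a+i}H^i(Y,\bW)=0$.
\end{lemma}
\begin{proof}
The Hodge filtration comes from the logarithmic de Rham complex on a good compactification \cite{SaM}. Its step $F^{a+i}$ starts in degree $i$, with $\Omega^i(\log)\otimes F^a$. So $F^{a+i}H^i$ is represented by closed global sections of this sheaf, and these vanish by hypothesis.
\end{proof}

\section{Shimura Curves}\label{sec:curves}

For a quadratic space $V$, with dual form $q\in\Sym^2V$, put
\[
R_n(V):=\Sym^nV/q\Sym^{n-2}V.
\]
This is isomorphic to the space of harmonic tensors. The orthogonal projection onto a nondegenerate subspace $V'$ induces a map $R_n(V)\to R_n(V')$. All levels below are neat.

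\subsection{Cohomology}
Let $B$ be an indefinite quaternion algebra over $\QQ$, and let $X_B/\QQ$ be the Shimura curve of $B^\times$ of level $U$. We write $X$ for the open modular curve obtained when $B=M_2(\QQ)$. Let $B^0$ be the space of elements of trace zero, with the form $\nrd$, and let $\bL$ be the coefficient system of weight zero attached to $R_m(B^0)$. Put
\[
H_B:=H^1(X_B,\bL(1)),\qquad H_X:=H^1(X,\bL(1)).
\]
After extending coefficients,
\[
H_B=\bigoplus_\sigma\sigma^U\otimes M_B(\sigma),
\]
where $\sigma$ runs over the finite parts of the cuspidal representations of $B^\times$ of weight $k$, and $M_B(\sigma)$ has rank two and Hodge types $(m,-m-1)$ and $(-m-1,m)$. In $H_X$ there is in addition an Eisenstein summand of type $(m,m)$. The $\ell$-adic realizations of $M_B(\sigma)$ are the Galois representations attached to $\sigma$. They are absolutely irreducible, determine $\sigma$, and are preserved by the Jacquet--Langlands correspondence.

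Let $\pi$ be the finite part of the representation generated by $f$, and $\pi^B$ its transfer to $B^\times$. We abbreviate $M:=M_f=M_{M_2(\QQ)}(\pi)$ and $M_B:=M_B(\pi^B)$. Since $f$ has no complex multiplication, the three-dimensional adjoint of each $\ell$-adic realization of $M$ is irreducible on every open subgroup of $G_\QQ$ \cite{Rib}.

The geometric components of $X_B$ are indexed by $\pi_0:=\QQ_{>0}^\times\backslash\bA_f^\times/\nrd(U)$. If $K$ is a quadratic imaginary field with character $\chi_K$ and $U$ is small enough, then $\chi_K$ defines a locally constant function $\varepsilon$ on $X_B$. The group $G_\QQ$ acts on $\varepsilon$ through $\chi_K$, and multiplication by $\varepsilon$ exchanges the components $\sigma$ and $\sigma\otimes\chi_K$.

\subsection{CM cycles}
At a CM point $[\tau,g]$, with $\tau$ fixed by $x\in B^0$, the Hodge classes in the fiber of $\bL$ are the multiples of $x^m$. A \emph{CM cycle} is a finite sum of CM points, each weighted by such a class. If it is defined over $F$, its cycle class is by (A1) an element
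\[
\AJ(z)\in H^2_{\mathrm{abs}}(X_B,\bL(1))=J_F(H_B).
\]
This is the Abel--Jacobi image of the corresponding algebraic cycle on the Kuga--Sato variety; see \cite{Nek,Bes,IS}.

Fix an embedding $K\subset B$ of a quadratic imaginary field, and let $\tau_0$ be the fixed point of $K^\times$ determined by $K\subset\CC$. For an open subgroup $U_K\subseteq U\cap\bA_{K,f}^\times$, let $C:=K^\times\backslash\bA_{K,f}^\times/U_K$, which maps to $X_B$ by $t\mapsto[\tau_0,t]$. Denote by $z_K$ the push-forward of $C$, weighted by $x^m$ for a fixed nonzero $x\in K\cap B^0$. Note that $\varepsilon z_K=z_K$. By Shimura reciprocity, $z_K$ is defined over $K$, and every cycle with CM by $K$ which is defined over $K$ is a combination of $B^\times(\bA_f)$-translates of the cycles $z_K$ of various levels.

Complex conjugation acts on $J_K(M)$; on the factor $M_\RR/M$ it acts through the infinite Frobenius. If $\lambda$ is a morphism over $\QQ$, then $\lambda_*\AJ(\ol z)$ is the conjugate of $\lambda_*\AJ(z)$. We regard $J(M)=J_\QQ(M)$ as a subgroup of $J_K(M)$.

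\begin{df}
Let $\cL_{B,K}(f)\subseteq J(M)$ be the span of the classes $\lambda_*\AJ(z_K+\ol z_K)$, for all levels and all morphisms $\lambda\colon H_B\to M$ over $\QQ$.
\end{df}

By the preceding discussion,
\begin{equation}\label{eq:sumK}
\cL_B(f)=\sum_{K\subset B}\cL_{B,K}(f).
\end{equation}

\subsection{Hecke correspondences}
Let $P=\QQ^2$ with its symplectic form, and let $\bS$ be the coefficient system on $X$ attached to $\Sym^mP$. The surface $\Sigma:=X\times_{\pi_0}X$ is open and closed in $X\times X$. It is the Shimura variety of the quadratic space $(M_2(\QQ),\det)$, and on it $\bS\boxtimes\bS^\vee$ is attached to $R_m(M_2(\QQ))$. On the diagonal $\Delta\colon X\to\Sigma$ this system projects to $\bL$ by $y^m\mapsto(y^0)^m$, where $y^0$ is the traceless part of $y$. Put
\[
E:=H^2(\Sigma,\bS\boxtimes\bS^\vee(1)).
\]
By the K\"unneth formula there is no cohomology in degrees $0$ and $1$. So an invariant class $u\in E$ defines
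\[
\delta(u):=\Delta^*\hat u\in H^2_{\mathrm{abs}}(X,\bL(1))=J_F(H_X).
\]
The map $\delta$ commutes with the diagonal action of $\GL_2(\bA_f)$. It is multiplied by $(-1)^m$ under the exchange of the two factors of $\Sigma$, which acts on $M_2(\QQ)$ by the main involution.

\begin{lemma}\label{lem:hecke}
If $u\in E$ is invariant over $K$, then $\delta(u)=\AJ(z)$ for a CM cycle $z$ on $X$ defined over $K$.
\end{lemma}
\begin{proof}
Extend $u$ by zero to $X\times X$. It has the lowest possible weight, so it is a $G_K$-equivariant endomorphism of the cuspidal cohomology $H^1_!(X,\bS)$. The Galois representations of distinct cuspidal representations are absolutely irreducible and not isomorphic. Hence, $\ell$-adically, the $G_\QQ$-equivariant endomorphisms are exactly the Hecke operators, and the $G_K$-equivariant ones are the operators $T_1+\varepsilon T_2$. As $u$ is rational, it has this form with rational $T_1$ and $T_2$. By uniqueness, $\hat u$ is the corresponding combination of absolute cycle classes.

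A local branch of a Hecke correspondence is the graph of some $y\in\GL_2(\QQ)$, weighted by a multiple of $y^m$. If $y$ is scalar, the weight projects to zero in $\bL$, and the branch contributes nothing. Otherwise the branch meets the diagonal transversally at the fixed points of $y$. These are CM points, and they appear with a multiple of $(y^0)^m$ as weight.
\end{proof}

\section{Forms of half-integral weight}\label{sec:half}

\subsection{Results of Waldspurger}
For a quadratic imaginary field $K=\QQ(\sqrt{-d})$, let $\mathrm{Ram}(K)$ be the set of primes $q$ such that $\pi_q$ has no nonzero $K_q^\times$-invariant linear form. At such a prime, $K_q$ is a field and $\pi_q$ is in the discrete series. By \cite{Tun,SaH},
\begin{equation}\label{eq:sign}
\epsilon(f)\,\epsilon(f\otimes\chi_K)=-(-1)^{\#\mathrm{Ram}(K)}.
\end{equation}

\begin{df}
The field $K$ is \emph{adapted} to $B$ if $\mathrm{Ram}(K)$ is the set of primes ramified in $B$, and $L(f\otimes\chi_K,k/2)\neq0$. Such a field embeds in $B$.
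\end{df}

We need the following results from \cite{Wa80,Wa91}.
\begin{enumerate}
\item[(W1)] There is a unique irreducible representation $\theta(\pi_q)$ of $\Mp_2(\QQ_q)$ such that $\pi_q\otimes\theta(\pi_q)$ is a quotient of the Weil representation $\cS(M_2(\QQ_q)^0)$, and the quotient map is unique up to scaling.
\item[(W2)] The holomorphic cusp forms of weight $m+\frac32$ form a semisimple, multiplicity-free $\Mp_2(\bA_f)$-module. It contains $\tilde\pi:=\bigotimes_q\theta(\pi_q)$ if and only if $\epsilon(f)=-1$.
\item[(W3)] Suppose that $\epsilon(f)=-1$ and that $K$ is adapted to $B$. Then the global theta lift of $\tilde\pi$ to the orthogonal group of $(B^0,-d\cdot\nrd)$ is nonzero. (The condition on $\mathrm{Ram}(K)$ says that the local lifts are nonzero, and the remaining obstruction is the central value of $L(f\otimes\chi_K,s)$; see also \cite{GQT}.)
\item[(W4)] If $\pi_q$ is in the discrete series, there is a quadratic extension $K_q$ of $\QQ_q$ such that $\pi_q$ has no nonzero $K_q^\times$-invariant linear form.
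\end{enumerate}
We also use a consequence of Howe's theory of joint harmonics \cite{How}.
\begin{enumerate}
\item[(H)] Consider a quadratic space of signature $(2,s)$, and a holomorphic cuspidal representation of weight $w$ with nonzero theta lift. Then the lift of some form of weight $w$ is nonzero for a Schwartz function whose archimedean component is $x^{w-1+s/2}$ times the Gaussian. Here $x$ is either complex coordinate on the positive plane.
\end{enumerate}

\begin{lemma}\label{lem:adapted}
If $\epsilon(f)=-1$ and $f$ transfers to $B$, there is a field adapted to $B$.
\end{lemma}
\begin{proof}
At the primes ramified in $B$ prescribe $K_q$ as in (W4), and ask that the other primes dividing the level split. Then $\mathrm{Ram}(K)$ is the ramification set of $B$, which has even cardinality. So $\epsilon(f\otimes\chi_K)=+1$ by \eqref{eq:sign}. By \cite[Theorem B]{FH}, infinitely many fields with this local behavior have nonzero central value.
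\end{proof}

\subsection{The Heegner line of the modular curve}
For Schwartz functions $\varphi$ on $M_2(\bA_f)^0$ and $\Phi$ on $M_2(\bA_f)$, and $n\in\QQ_{>0}$, let $Z(n,\varphi)$ and $Z(n,\Phi)$ be Kudla's weighted special cycles \cite{Ku97} on $X$ and on $\Sigma$. We give the component defined by a vector $y$ the weight $y^m$. These cycles are defined over $\QQ$. The $Z(n,\varphi)$ span the CM cycles defined over $\QQ$, since suitable characteristic functions give the translates of $z_K+\ol z_K$.

By the theorem of Funke and Millson \cite[Theorem 1.1]{FM}, the series
\[
\mathbf Z(\Phi):=\sum_{n>0}[Z(n,\Phi)]\,q^n
\]
is a cusp form of weight $m+2$ with coefficients in $E_\CC$. It is the class of a theta function, so its dependence on $\Phi$ is equivariant for the Weil representation.

Write $M_2(\QQ)=\QQ\oplus M_2(\QQ)^0$ and $\vartheta(\varphi_0):=\sum_{s\in\QQ}\varphi_0(s)q^{s^2}$. The computation in the proof of Lemma~\ref{lem:hecke} gives
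\begin{equation}\label{eq:pullback}
\delta\bigl(\mathbf Z(\varphi_0\otimes\varphi)\bigr)=\vartheta(\varphi_0)\cdot\sum_{n>0}\AJ(Z(n,\varphi))\,q^n.
\end{equation}
The next statement is a higher weight Gross--Kohnen--Zagier theorem. For $X_0(N)$ a stronger modularity result is in \cite{Du}. We need all levels, and give a proof by the restriction argument of \cite{YZZ}.

\begin{prop}\label{prop:gkz}
The space $\cL(f)$ has dimension at most one. Suppose that it has a nonzero element $z_f$. Then $\epsilon(f)=-1$, and for every $\varphi$ and every morphism $\mu\colon H_X\to M$ over $\QQ$,
\[
\sum_{n>0}\mu_*\AJ(Z(n,\varphi))\,q^n=g_{\varphi,\mu}\cdot z_f,
\]
where the $g_{\varphi,\mu}$ are cusp forms of weight $m+\frac32$ which span $\tilde\pi$.
\end{prop}
\begin{proof}
Apply a linear form $l$ on $\cL(f)_\CC$ to the left-hand side, and call the result $g^l_{\varphi,\mu}$. By \eqref{eq:pullback}, its product with any $\vartheta(\varphi_0)$ is a cusp form, depending equivariantly on $\varphi_0\otimes\varphi$. The $\vartheta(\varphi_0)$ depend equivariantly on $\varphi_0$ and have no common zero, even at the cusps. Dividing, we find that $g^l_{\varphi,\mu}$ is a cusp form of weight $m+\frac32$ and that $\varphi\mapsto g^l_{\varphi,\mu}$ is $\Mp_2(\bA_f)$-equivariant.

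As the level varies, the morphisms $\mu$ form a copy of $\pi\cong\pi^\vee$, and $(\varphi,\mu)\mapsto g^l_{\varphi,\mu}$ is $\GL_2(\bA_f)$-invariant. By (W1) and (W2), the maps with these two properties form a space of dimension at most one, and a nonzero one has image $\tilde\pi$. Since $l$ is determined by its map, the result follows.
\end{proof}

If $K\subset B$, we can write $B=K\oplus Kj$, where $jx=\ol xj$ for $x\in K$ and $j^2=b$ is a positive rational number. Let $\pr_K$ be the orthogonal projection from the cusp forms of weight $m+2$, for all congruence subgroups, onto the span of those with complex multiplication by $K$.

\begin{lemma}\label{lem:coeff}
Suppose that $\epsilon(f)=-1$ and that $K$ is adapted to $B$. There are $g\in\tilde\pi$, a function $\varphi_0$ and $n\in b\Nm(K^\times)$ such that the $n$th Fourier coefficient of $\pr_K(g\,\vartheta(\varphi_0))$ is nonzero.
\end{lemma}
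\begin{proof}
Since $d$ is a norm from $K$, the space $(B^0,-d\cdot\nrd)$ is isometric to $(K,b\Nm)\oplus\langle-1\rangle$. By (W3) and (H), some $g$ has a nonzero lift for an archimedean function equal to $x^{m+1}$ times the Gaussian. The rational points of the orthogonal group are dense in the real ones. So, after changing the finite Schwartz function, we can assume that the lift is nonzero at the identity and that this function is a pure tensor.

The value at the identity is then the Petersson product of $g\,\vartheta(\varphi_0)$ with a series $\sum_{x\in K}\varphi'(x)x^{m+1}q^{b\Nm(x)}$. This series is fixed by $\pr_K$, and its coefficients are supported on $b\Nm(K^\times)$. Finally, cusp forms whose coefficients have disjoint supports are orthogonal, by the Rankin--Selberg method.
\end{proof}

\section{A Shimura fourfold}\label{sec:four}

From now on $B=K\oplus Kj$ is an indefinite division algebra to which $f$ transfers. In this section all varieties and objects are taken over $K$.

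\subsection{The varieties}
Give $W_2:=P\otimes K$ the skew-hermitian form $s(u\otimes x,v\otimes y)=\langle u,v\rangle\,\ol xy$. The same formula extends $s$ to the right $B$-module $W_2\otimes_KB=P\otimes B$. Consider the groups
\begin{align*}
G_B&:=\{(\beta,g)\in B^\times\times\GL_2:\nrd\beta=\det g\},\\
G_C&:=\{(t,g)\in K^\times\times\GL_2:\Nm t=\det g\}\subset G_B.
\end{align*}
They act by isometries on $P\otimes B$ through $u\otimes x\mapsto gu\otimes\ol\beta^{\,-1}x$, and $G_C$ preserves $W_2$.

Let $h$ be the point of the Shimura datum of $G_C$ given by $\tau_0$ and a point of the upper half plane. Then $h(z)$ acts on $W_2\otimes\RR$ with eigenvalues $1$ and $(z/\ol z)^{\pm1}$. Choose a hermitian multiple of $s$ for which the first eigenline is positive; the second one is then negative. Adding a positive line $W_1$, we obtain a space $W=W_2\oplus W_1$ of signature $(2,1)$.

Let $G$ be the identity component of the isometry group of the skew-hermitian $B$-module $W\otimes_KB$. Over $\RR$ it is $\SO(4,2)$, and $\mathrm U(W)\subset G$ is the usual embedding of $\mathrm U(2,1)$. The maps $G_C\to G_B\to G$ and $G_C\to\mathrm U(W)\to G$ give a commutative square of Shimura varieties:
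\[
\begin{CD}
Y @>>> S_B\\
@VVV @VVV\\
T @>>> S.
\end{CD}
\]
Here $S$ is a fourfold and $T$ is a Picard modular surface. Their Baily--Borel boundaries have dimension at most one and zero, respectively.

We use levels $U_K\subset U_B$ and $U$, for $K^\times$, $B^\times$ and $\GL_2$, such that $\Nm(U_K)=\nrd(U_B)=\det(U)$. Such triples are cofinal. Because $\QQ_{>0}^\times\cap\widehat{\mathbb Z}^\times=1$, at these levels
\[
S_B=X_B\times_{\pi_0}X,\qquad Y=C\times_{\pi_0}X.
\]
So $S_B$ is open and closed in $X_B\times X$, and $Y=C\times_{X_B}S_B$. There is also a cartesian square with finite \'etale vertical maps:
\begin{equation}\label{eq:cart}
\begin{CD}
Y @>{\Delta}>> Y\times_CY\\
@V{\rho}VV @VV{\rho}V\\
X @>{\Delta}>> \Sigma.
\end{CD}
\end{equation}
We pass freely to the limit over the levels, and scale push-forwards by volumes so that they are compatible with this limit. For example, $\rho_*$ becomes integration over $[K^1]:=K^1\backslash K^1(\bA)$, where $K^1$ is the torus of elements of norm one.

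\subsection{The coefficients}
The standard representation of $G$ is $V=W\otimes_KB$, regarded as a $K$-vector space. Under $\mathrm U(W)$ it is $W\oplus W^\vee$. Let $\bV$ be the system on $S$ attached to $R_{2m}(V)$. On $T$, let $\bW_1$ and $\bW_2$ be attached to $\Sym^mW$ and $\Sym^mW^\vee$, and let $\bW$ be attached to the part of $R_{2m}(W\oplus W^\vee)$ of bidegree $(m,m)$. Projection and multiplication give maps on $T$:
\[
\bV\longrightarrow\bW\longleftarrow\bW_1\otimes\bW_2.
\]

Projecting $V$ onto $P\otimes B$ gives maps $\bV\to\bL\boxtimes\bL$ on $S_B$, and $\bW\to\bL$ on $Y$. On $Y$, the part of bidegree $(m,m)$ of $\bL\boxtimes\bL$ is $x^m\otimes\bL$, where $x\in K\cap B^0$. So the composite $\bV\to\bW\to\bL$ agrees, up to a nonzero constant, with $\bV\to\bL\boxtimes\bL$ followed by contraction with $x^m$ in the first factor.

In the same way $\bW_1$ and $\bW_2$ project on $Y$ to $\bS\otimes\kappa$ and $\bS^\vee\otimes\kappa^{-1}$, where $\kappa$ has rank one and comes from $C$. Hence $\bW_1\boxtimes\bW_2$ projects on $Y\times_CY$ to $\rho^*(\bS\boxtimes\bS^\vee)$. On the diagonal, the two resulting maps to $\bL$ are nonzero multiples of the Cartan product.

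In the limit over the levels, put
\[
\mathbf H:=H^2(S,\bV(1)),\qquad \mathbf A:=H^1(T,\bW_1)\otimes H^1(T,\bW_2)(1).
\]
Both are semisimple by Lemma~\ref{lem:ss}. Restriction and cup product give morphisms
\[
\mathbf H\xrightarrow{\ r\ }H^2(T,\bW(1))\xleftarrow{\ \cup\ }\mathbf A.
\]
For $t\in\mathbf A$, write $\rho_*t\in E$ for the push-forward of its restriction to $Y\times_CY$. For $c\in\mathbf H$, restrict $c$ to $S_B$ and extend it by zero to $X_B\times X$. By Poincar\'e duality on $X_B$ this gives a linear map
\[
c_*\colon H_B\to H_X,
\]
which is a morphism over $K$ when $c$ is invariant.

\begin{prop}\label{prop:vanish}\hfill
\begin{enumerate}
\item $H^0(S,\bV)=H^1(S,\bV)=0$.
\item $F^{2m+1}\mathbf H=0$.
\item Every morphism $H^1(T,\bW(1))\to H_X$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
The representation $R_{2m}(V)$ is irreducible and nontrivial, and a lattice in $\SO(4,2)$ has no first cohomology with finite-dimensional coefficients \cite[Chapter IX]{Mar}. This proves (1).

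For (2), let $e$ span $F^1V$ at a point of $S$. There are bases $v_1,\dots,v_4$ of $F^0V/F^1V$ and $\xi_1,\dots,\xi_4$ of $\Omega^1$ for which the map of Lemma~\ref{lem:higgs} is
\[
\eta\otimes e^{2m}\longmapsto 2m\sum_i(\xi_i\wedge\eta)\otimes e^{2m-1}v_i.
\]
It is injective on $2$-forms, because $\dim S>2$. So $F^{2m+2}H^2(S,\bV)=0$, which is (2).

For (3), after exchanging $W$ and $W^\vee$ if necessary, choose a basis $e_1,e_2,e_0$ of $W$ with $e_1,e_2$ of type $(0,0)$ and $e_0$ of type $(-1,1)$. The last step $F^m\bW$ consists of the elements $Q\cdot(e_0^\vee)^m$, where $Q$ is a form of degree $m$ in $e_1,e_2$. The tangent space has a basis $X_1,X_2$, where $X_a$ sends $e_a$ to $e_0$ and $e_0^\vee$ to $-e_a^\vee$. The relation $\sum_ie_ie_i^\vee=0$ identifies $F^{m-1}/F^m$ with the pairs of forms of degree $m$, and
\[
X_a\bigl(Q(e_0^\vee)^m\bigr)=-\sum_{i=1}^2(e_i\partial_aQ+m\delta_{ai}Q)\,e_i^\vee(e_0^\vee)^{m-1}.
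\]
Suppose that a $1$-form with components $Q_1,Q_2$ is in the kernel of the map of Lemma~\ref{lem:higgs}, and put $D=\partial_1Q_2-\partial_2Q_1$. Then $mQ_2=-e_1D$ and $mQ_1=e_2D$. Euler's formula gives
\[
mD=-\partial_1(e_1D)-\partial_2(e_2D)=-(m+1)D.
\]
So $D=0$ and $Q_1=Q_2=0$. Therefore $F^mH^1(T,\bW(1))=0$. The Hodge types of $H_X$ are $(m,-m-1)$, $(-m-1,m)$ and $(m,m)$, so by Hodge symmetry a subobject of $H_X$ with $F^m=0$ is zero.
\end{proof}

\subsection{Theta classes}
We first recall some facts from \cite[\S1 and \S12]{JL}. Let $\sigma=\sigma(\psi)$ be the representation of weight $m+2$ attached to a Hecke character $\psi$ of $K$, realized on holomorphic forms. Then $\sigma=\bigoplus_a\sigma^a$, where $a$ runs over $\bA_f^\times/\Nm(\bA_{K,f}^\times)$ and $\sigma^a$ consists of the vectors whose Whittaker function is supported on the matrices with determinant in the class $a$. The sum is orthogonal, and $y\in\GL_2(\bA_f)$ maps $\sigma^a$ to $\sigma^{a\det y}$. For $a\in\QQ_{>0}$, the space $\sigma^a$ is spanned by the theta lifts of $\psi$ through the quadratic space $(K,a\Nm)$.

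We write $\sigma^a\boxtimes\ol{\sigma^{a'}}\subset E_\CC$ for the span of the restrictions to $\Sigma$ of the products of the corresponding holomorphic and anti-holomorphic $1$-forms.

\begin{prop}\label{prop:theta}
There are classes $\Theta_\varphi\in\mathbf H_\CC$ and $t_\varphi\in\mathbf A_\CC$, indexed by a set of Schwartz functions, with the following properties.
\begin{enumerate}
\item The span of the $\Theta_\varphi$ is stable under $G(\bA_f)$, and $r(\Theta_\varphi)=\cup(t_\varphi)$.
\item For some $\varphi$, the component of $(\Theta_\varphi)_*$ from the $\pi^B$-part of $H_B$ to the $\pi$-part of $H_X$ is nonzero.
\item Possibly after exchanging the factors of $\Sigma$, the span of the $\rho_*t_\varphi$ contains $\sigma^1\boxtimes\ol{\sigma^b}$ for every $\sigma$ as above.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Construction.} The reduced trace of $s$ makes $W\otimes_KB$ a symplectic space over $\QQ$. Its metaplectic $\CC^1$-extension splits over $G(\bA)$, compatibly with rational points \cite{Ku94,IP}. Let $\omega$ be the resulting Weil representation and $\theta$ its theta functional.

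The group $G_B(\bA)$ acts on the factor $\cS(B(\bA))$ of $\omega$ belonging to $P\otimes B$. This action differs from the usual Weil representation for similitudes \cite{HK} by an automorphic character. That character is trivial on the diagonal scalars, so it is a quadratic character of $\det g$. Now $\det g$ is the restriction of the spinor norm of $G$. So, after twisting the splitting, we can assume that the two actions agree.

Let $V_+$ be the positive part of $V_\RR$ at $h$, with orthonormal basis $v_1,\dots,v_4$. The Fock model of $\omega_\infty$ is a polynomial ring, with variables $w_1,\dots,w_4$ belonging to $V_+$. The $(1,0)$-forms and the $(0,1)$-forms at $h$ have corresponding bases $\xi_i$ and $\ol\xi_i$. The Schwartz form of Funke and Millson is, up to a constant,
\[
\phi=\Bigl(\sum_iw_i\xi_i\Bigr)\wedge\Bigl(\sum_iw_i\ol\xi_i\Bigr)\otimes\Bigl(\sum_iw_iv_i\Bigr)^{2m}.
\]
It is invariant under $\SO(4)\times\SO(2)$ and closed \cite[\S\S5--6]{FM}. So for each vector $\varphi$ in the finite part of $\omega$, the function $g\mapsto\theta(\omega(g)(\phi\otimes\varphi))$ is a closed $\bV$-valued form on $S$. Let $\Theta_\varphi$ be its class.

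\emph{Proof of (1).} The symplectic space is the orthogonal sum of $W$ and $Wj$, and the second summand is the first with its form multiplied by $-b<0$. Choose a splitting over $\mathrm U(W)(\bA)$ for one summand \cite{Ku94}. It determines one for the other, in such a way that $\omega=\omega_1\otimes\omega_2$ and $\theta=\theta_1\theta_2$ on $\mathrm U(W)(\bA)$. We take as indices the pure tensors $\varphi=\varphi_1\otimes\varphi_2$.

Use the basis $e_1,e_2,e_0$ from the previous proof, and let $\zeta_1,\zeta_2$ be the $(1,0)$-forms on the ball dual to $X_1,X_2$. Under $\mathrm U(2)$, the span of the $w_i$ is the sum of two dual planes. One has a basis $z_1,z_2$ dual to $e_1,e_2$, and the other has a basis $z_1',z_2'$ dual to $e_1^\vee,e_2^\vee$. Because $-b<0$, these planes belong to different factors of $\omega_\infty$. Number the factors so that their Fock models are $\CC[z_1,z_2,z_0]$ and $\CC[z_1',z_2',z_0']$. If we restrict $\phi$ to the ball and project to $\bW$, we obtain a nonzero multiple of $\phi_1\wedge\phi_2$, where
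\[
\phi_1=\Bigl(\sum_{a=1}^2z_a\zeta_a\Bigr)\otimes\Bigl(\sum_{a=1}^2z_ae_a\Bigr)^m,\qquad
\phi_2=\Bigl(\sum_{a=1}^2z'_a\ol\zeta_a\Bigr)\otimes\Bigl(\sum_{a=1}^2z'_ae^\vee_a\Bigr)^m.
\]

The form $\phi_1$ is closed. Indeed, up to constants, $X_a$ acts in $\omega_1$ by $z_az_0$ and $\ol X_a$ by $\partial^2/\partial z_a\partial z_0$. So $\ol X_a$ kills $\phi_1$, both through $\omega_1$ and through the coefficients. The total action of $X_a$ is $z_a$ times an expression independent of $a$, so $d\phi_1$ is a multiple of $(\sum z_a\zeta_a)\wedge(\sum z_a\zeta_a)=0$. The same argument applies to $\phi_2$.

Under $\mathrm S(\mathrm U(2)\times\mathrm U(1))$ the vacuum vector of $\omega_1$ transforms like $e_0$, and $\zeta_a$ like $e_a\otimes e_0^\vee$. So this group fixes $\phi_1$. After twisting the first splitting by an automorphic character of the determinant, all of $\mathrm U(2)\times\mathrm U(1)$ fixes $\phi_1$, and then also $\phi_2$. Thus $\phi_i\otimes\varphi_i$ defines a class $\eta_i\in H^1(T,\bW_i)_\CC$, and (1) holds with $t_\varphi$ a fixed multiple of $\eta_1\otimes\eta_2$.

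\emph{Proof of (2).} By linearity we may instead take $\varphi$ to be a pure tensor for the decomposition $(P\otimes B)\oplus(W_1\otimes_KB)$. On $S_B$ the second factor contributes a theta constant, which we can take to be nonzero.

Pair the restricted form with the product of an anti-holomorphic form in $\pi$ and a holomorphic form in $\pi^B$. Among the components of the restriction of $\phi$, the weights select exactly one. It is the $k$th power of a Fock variable of $P\otimes B$ which is an eigenvector for the compact torus. In the model $\cS(B_\RR)$ it is $x^k$ times the Gaussian, for a complex coordinate $x$ on the positive plane. The pairing is therefore the integral over $G_B$ of the two cusp forms against Shimizu's theta kernel, with its second quaternionic variable equal to $1$.

By Shimizu's theorem \cite{Shi,HK}, the theta lift of $\pi$ is $\pi^B\boxtimes\pi^B$. By (H), the lifts with this archimedean function contain all products of two forms of extreme weight. Some of these are nonzero when the second variable is $1$. So the integral is nonzero for suitable data, which proves (2).

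\emph{Proof of (3).} Take each $\varphi_i$ to be a pure tensor for $W=W_2\oplus W_1$, with nonzero theta constant on $W_1$. On $Y$ the form $\phi_1$ becomes $z_1^{m+1}\zeta_1\otimes e_1^m$, and similarly for $\phi_2$.

Let $\theta^a(g,t)$ denote a theta kernel on $G_C$ for the space $(K,a\Nm)$, with archimedean function a harmonic polynomial of degree $m+1$ times the Gaussian. Then the restrictions of $\eta_1$ and $\eta_2$ to $Y$ are given, in some order, by $\theta^1$ and $\ol{\theta^b}$, each multiplied by a character of $t$. These two characters are inverse to each other, by our normalization on $G_B$. So $\rho_*t_\varphi$ is supported where the determinant is a norm $\Nm t$, and there it is given up to a constant by
\[
\int_{[K^1]}\theta^1(g_1,tu)\,\ol{\theta^b(g_2,tu)}\,du=\sum_\psi\theta^1(g_1;\psi)\,\ol{\theta^b(g_2;\psi)}.
\]
Here $\theta^a(\cdot\,;\psi)\in\sigma(\psi)^a$ is the theta lift of $\psi$. The sum is finite, and has one unitary Hecke character $\psi$ for each character of $[K^1]$. Translating the Schwartz function of $\theta^1$ by $u\in K^1(\bA_f)$ multiplies the term of $\psi$ by $\psi(u)^{-1}$. So each term lies in the span of the $\rho_*t_\varphi$, and as the Schwartz functions vary these terms span $\sigma(\psi)^1\boxtimes\ol{\sigma(\psi)^b}$.
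\end{proof}

\section{Comparison of the Abel--Jacobi images}\label{sec:comp}

\subsection{The basic identity}

\begin{prop}\label{prop:key}
Let $c\in\mathbf H$ and $t\in\mathbf A$ be invariant classes such that $r(c)=\cup(t)$. Then, up to a nonzero constant,
\[
c_*\AJ(z_K)=\delta(\rho_*t)\qquad\text{in }J_K(H_X).
\]
\end{prop}
\begin{proof}
By Proposition~\ref{prop:vanish}(1) and the K\"unneth formula, (A2) applies on $S$ and on $T\times T$. So we have lifts $\hat c$ and $\hat t$. Let $I\in H^2_{\mathrm{abs}}(X,\bL(1))$ be obtained by restricting $\hat c$ to $Y$, projecting the coefficients to $\bL$, and applying $\rho_*$. We compute $I$ in two ways.

First restrict through $S_B$. Since $Y=C\times_{X_B}S_B$, the projection formula shows that $I$ is the image of the cycle class of $z_K$ under the absolute correspondence $\hat c|_{S_B}$. This correspondence induces $c_*$ on geometric cohomology. So $I=c_*\AJ(z_K)$, by the functoriality of (A1).

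Now restrict through $T$. In $H^2_{\mathrm{abs}}(T,\bW(1))$, the restriction of $\hat c$ and the pull-back of $\hat t$ along the diagonal have the same geometric class. By (A1) their difference lies in $J_K(H^1(T,\bW(1)))$. Its image in $J_K(H_X)$ is zero, by Proposition~\ref{prop:vanish}(3). Base change in \eqref{eq:cart} then gives
\[
I=\rho_*\Delta^*\bigl(\hat t|_{Y\times_CY}\bigr)=\Delta^*\rho_*\bigl(\hat t|_{Y\times_CY}\bigr).
\]
The class $\rho_*(\hat t|_{Y\times_CY})$ is the unique lift of $\rho_*t$, so $I=\delta(\rho_*t)$.
\end{proof}

\subsection{The Jacquet--Langlands isomorphism}
Let $\mathbf H_1\subseteq\mathbf H$ consist of the classes $c$ such that $r(\gamma c)$ is in the image of $\cup$ for all $\gamma\in G(\bA_f)$. It is an intersection of kernels of morphisms, hence a subobject. It is stable under $G(\bA_f)$, and its complexification contains every $\Theta_\varphi$.

\begin{thm}\label{thm:JL}
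There is an isomorphism $M_B\cong M$ in $\cR_\QQ$. Moreover, in the limit over the levels, every morphism $H_B\to M$ over $\QQ$ is a linear combination of composites $\mu\circ c_*$, where $c\in\mathbf H_1$ is invariant and $\mu\colon H_X\to M$ is a morphism over $\QQ$.
\end{thm}
\begin{proof}
For each $\mu$, send $c\in\mathbf H_1$ to the restriction of $\mu\circ c_*$ to the $\pi^B$-part of $H_B$. This is a morphism
\[
\mathbf H_1\longrightarrow(\pi^B)^\vee\otimes(M_B^\vee\otimes M)
\]
over $K$. Let $N\subseteq M_B^\vee\otimes M$ be the smallest subobject such that all these morphisms land in $(\pi^B)^\vee\otimes N$. It is nonzero by Proposition~\ref{prop:theta}(2).

The Hodge types of $M_B^\vee\otimes M$ are $(0,0)$, with multiplicity two, and $\pm(2m+1,-2m-1)$. By Proposition~\ref{prop:vanish}(2) and Hodge symmetry, $N$ is of type $(0,0)$, so its rank is at most two. On the other hand, each $\ell$-adic realization of $M_B^\vee\otimes M$ is the sum of a line fixed by $G_\QQ$ and a three-dimensional representation which is irreducible under $G_K$. So $N$ has rank one, and each of its $\ell$-adic realizations is that line. A generator of $N$ is a nonzero morphism $M_B\to M$ over $\QQ$, hence an isomorphism.

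Let $\Lambda$ be the space of morphisms $H_B\to M$ over $K$, in the limit over the levels. Only $\pi^B$ and $\pi^B\otimes\chi_K$ have the same Galois representation as $\pi$ over $K$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda_\QQ\oplus\Lambda_\QQ\varepsilon,
\end{equation}
where $\Lambda_\QQ\cong\pi^B$ is the space of morphisms over $\QQ$. The two summands are irreducible $B^\times(\bA_f)$-modules, and they are not isomorphic because $f$ has no complex multiplication.

The span of the $\mu\circ c_*$, for invariant $c\in\mathbf H_1$, is a submodule of $\Lambda$, since $G_B(\bA_f)$ surjects onto $B^\times(\bA_f)$. Its projection to $\Lambda_\QQ$ is nonzero, since $\mathbf H_1$ is semisimple and $N$ is a nonzero trivial object. So this span contains $\Lambda_\QQ$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $f$ be a newform of even weight $k\geq4$, with trivial character and without complex multiplication, and let $B$ be an indefinite quaternion division algebra to which $f$ transfers.
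\begin{enumerate}
\item For every quadratic imaginary field $K\subset B$ we have $\cL_{B,K}(f)\subseteq\cL(f)$.
\item If $K$ is adapted to $B$, then $\cL_{B,K}(f)=\cL(f)$.
\item We have $\cL_B(f)=\cL(f)$. This space has dimension at most one, and is zero if $\epsilon(f)=+1$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $c\in\mathbf H_1$ be invariant. Since $\mathbf A$ is semisimple, $r(c)=\cup(t)$ for an invariant class $t$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:hecke}, $c_*\AJ(z_K)=\AJ(z')$ for a CM cycle $z'$ on $X$ defined over $K$. By Theorem~\ref{thm:JL}, for any $\lambda\in\Lambda_\QQ$ we get
\[
\lambda_*\AJ(z_K)=\sum_i(\mu_i)_*\AJ(z_i'),
\]
with the $\mu_i$ defined over $\QQ$. Adding the complex conjugate identity shows that $\lambda_*\AJ(z_K+\ol z_K)\in\cL(f)$.

(2) We may suppose that $\cL(f)$ has a nonzero generator $z_f$, so that $\epsilon(f)=-1$. Let
\[
\mathbf P:=\{(c,t)\in\mathbf H\oplus\mathbf A: r(c)=\cup(t)\},
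\]
a semisimple object. Consider its image in $E$ under $(c,t)\mapsto\rho_*t$. Let $\mathbf Q$ be the sum of all the translates of this image under the diagonal action of $\GL_2(\bA_f)$ and the exchange of the two factors. We claim that
\begin{equation}\label{eq:claim}
\mu_*\delta(u)+\ol{\mu_*\delta(u)}\in\cL_{B,K}(f)
\end{equation}
for every invariant $u\in\mathbf Q$ and every $\mu\colon H_X\to M$ over $\QQ$. By semisimplicity and the equivariance of $\delta$, it is enough to treat $u=\rho_*t$ with $(c,t)\in\mathbf P$ invariant. Then $\mu_*\delta(u)$ is a multiple of $(\mu\circ c_*)_*\AJ(z_K)$ by Proposition~\ref{prop:key}. Write $\mu\circ c_*=\lambda+\lambda'\varepsilon$ as in \eqref{eq:Lambda}. Since $\varepsilon z_K=z_K$, this class is $(\lambda+\lambda')_*\AJ(z_K)$, and \eqref{eq:claim} follows.

It remains to produce $z_f$ from an invariant class in $\mathbf Q$. Let $e_K$ be the projector of the cuspidal part of $E$ onto the components whose first factor has complex multiplication by $K$. At each level it is a polynomial in the good Hecke operators of $\SL_2$, acting on the first factor. Under the theta correspondence these operators match the same operators in the variable $q$ (Eichler's commutation relation), so
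\[
e_K\mathbf Z(\Phi)=\pr_K\mathbf Z(\Phi).
\]
Together with \eqref{eq:pullback} and Proposition~\ref{prop:gkz}, this gives
\[
\mu_*\delta\bigl(e_K\mathbf Z(\varphi_0\otimes\varphi)\bigr)=\pr_K\bigl(g_{\varphi,\mu}\,\vartheta(\varphi_0)\bigr)\cdot z_f.
\]
By Lemma~\ref{lem:coeff} there are $\mu$, a rational-valued $\Phi$ and $n\in b\Nm(K^\times)$ such that, for
\[
u:=e_K[Z(n,\Phi)],
\]
the class $\mu_*\delta(u)$ is a nonzero multiple of $z_f$. The class $u$ is invariant over $\QQ$.

The correspondence $Z(n,\Phi)$ acts on cusp forms as an average of elements of $\GL_2(\bA_f)$ of determinant $n$. If $\sigma$ has complex multiplication by $K$, it therefore maps $\sigma^a$ to $\sigma^{ab}$. So the part of $u$ which is holomorphic in the first variable lies in the sum of the spaces $\sigma^{ab}\boxtimes\ol{\sigma^a}$. Each of these is a diagonal translate of $\sigma^1\boxtimes\ol{\sigma^b}$, because $b^2$ is a norm. By Proposition~\ref{prop:theta}(1) and (3), this part of $u$ lies in $\mathbf Q_\CC$. The transpose of $Z(n,\Phi)$ is a special cycle with the same index $n$, so the remaining part of $u$ lies in $\mathbf Q_\CC$ too. Hence $u\in\mathbf Q$, and \eqref{eq:claim} gives $z_f\in\cL_{B,K}(f)$.

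(3) The inclusion $\cL_B(f)\subseteq\cL(f)$ follows from (1) and \eqref{eq:sumK}. The assertions on the dimension are in Proposition~\ref{prop:gkz}. If $\cL(f)\neq0$, an adapted field exists by Lemma~\ref{lem:adapted}, and (2) gives equality.
\end{proof}

\subsection{Applications}
Write $z_f$ for a generator of $\cL(f)$, or $0$ if this space is zero. Projecting to one factor of $J(M)$ gives:

\begin{cor}
Fix one realization, complex or $\ell$-adic. If $z_f$ is nonzero in it, then for every $B$ to which $f$ transfers and every $K$ adapted to $B$, some cycle with CM by $K$ over a curve $X_B$ is defined over $\QQ$ and has nonzero image in it. If $z_f$ is zero in it, then so is the image of every rational CM cycle on every Shimura curve.
\end{cor}

We now return to the setting of \cite{BDIS,IS,Mas}. Suppose that the level of $f$ is $pN^-N^+$, with the three factors pairwise coprime and $N^-$ a product of an odd number of distinct primes. Let $B$ have discriminant $pN^-$. Let $K$ be a quadratic imaginary field with units $\pm1$, in which the primes dividing $pN^-$ are inert and those dividing $N^+$ split.

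Fix an embedding $\ol\QQ\subset\CC_p$, and a nonzero morphism $\lambda\colon H_B\to M_f$ at Eichler level $N^+$. On $p$-adic de Rham realizations, $\lambda$ pulls back the class $\omega_f$ to a form $f_B$ on $X_B$. We use this form to normalize the $p$-adic $L$-function $L_p(f_B,K,s)$. Write $\AJ_p(z_f)(\omega_f)$ for the $p$-adic Abel--Jacobi image of $z_f$, evaluated at $\omega_f$ as in \cite{IS,Mas}.

\begin{cor}\label{cor:padic}
Suppose that $\epsilon(f)=-1$. For every $p$, $N^-$ and $K$ as above there is an algebraic number $c$ such that
\[
L_p'(f_B,K,k/2)=c\cdot\AJ_p(z_f)(\omega_f).
\]
\end{cor}
\begin{proof}
By \cite[\S9]{IS}, the left-hand side is the value at $f_B$ of the $p$-adic Abel--Jacobi image of a CM cycle $z$ on $X_B$, defined over $K$ and with algebraic coefficients. So it is the value at $\omega_f$ of the image of $\lambda_*\AJ(z)$. Pass to a level where $\varepsilon$ is defined, and write $z=z_++\varepsilon z_-$ with $z_\pm$ defined over $\QQ$.

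The map $\lambda\varepsilon$ is a morphism over $\QQ$ to $M_f\otimes\chi_K=M_{f\otimes\chi_K}$. The hypotheses on $K$ give $\epsilon(f\otimes\chi_K)=+1$. So $z_-$ contributes zero, by Theorem~\ref{thm:main} applied to $f\otimes\chi_K$. By the same theorem for $f$, the class $\lambda_*\AJ(z_+)$ is an algebraic multiple of $z_f$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Our comparison holds for Abel--Jacobi images, and not in Chow groups. Even to state it in Chow groups one needs a correspondence inducing the isomorphism of Theorem~\ref{thm:JL}. This would follow from the algebraicity of the invariant classes in $\mathbf H_1$, which we do not know.

We have also not proved that $z_f\neq0$ when $L'(f,k/2)\neq0$. This is the expected injectivity of the Abel--Jacobi map. Theorem~\ref{thm:main} shows that it is a single question for all quaternion algebras. It can therefore be studied on whichever curve is most convenient: through $q$-expansions on $X_0(N)$, or through $p$-adic integration on a Mumford curve.

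Finally, Corollary~\ref{cor:padic} covers only the central point. The derivatives at the other critical points computed in \cite{Mas} involve the twists of $M_f$ by Hecke characters of $K$. For these, the local signs single out one quaternion algebra, so there is no second family of CM cycles to compare with. One may hope that a version of Proposition~\ref{prop:key} in other bidegrees relates them instead to diagonal cycles on modular curves.

\end{document}
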